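\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,bm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand\bR{\mathbb{R}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\bS{\mathbb{S}}
\newcommand\bB{\mathbb{B}}
\newcommand\frA{\mathfrak{A}}
\newcommand\frB{\mathfrak{B}}
\newcommand\cC{\mathcal{C}}
\newcommand\cP{\mathcal{P}}
\newcommand\bbeta{\bm{\beta}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Dynamic programming principle]
{On the dynamic programming principle for uniformly nondegenerate
stochastic differential games with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the dynamic programming principle, with arbitrary and
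randomized stopping times, for uniformly nondegenerate stochastic
differential games in bounded domains. All coefficients may be
discontinuous in the state variable, provided that the state equation
has pathwise uniqueness. No solvability of the Isaacs equation is
assumed, and the value function is shown to be its only
$L_d$-viscosity solution. For this characterization, pathwise
uniqueness cannot be traded for continuity: we construct a uniformly
elliptic Isaacs equation with H\"older continuous coefficients whose
Dirichlet problem has two viscosity solutions.
\end{abstract}

\maketitle

\section{Introduction}

The dynamic programming principle is the link between a stochastic
differential game and its Isaacs equation. For nonrandom times it goes
back to Fleming and Souganidis \cite{FS}. Other proofs and settings
are due to \'Swi\k{e}ch \cite{Sw}, Buckdahn and Li \cite{BL}, and
Kovats \cite{Ko}.

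Krylov \cite{Kr13} proved it for uniformly nondegenerate games in
domains, with arbitrary and randomized stopping times and with
measurable discount and running payoff. He assumed that the state
equation is uniquely solvable, that its coefficients $\sigma$ and $b$
are uniformly continuous, and that the Isaacs equation has $W^2_d$
solutions in subdomains exhausting the domain. In \cite{Kr14} he
removed the last assumption for Lipschitz $\sigma$ and $b$. Neither
paper characterizes the value as a viscosity solution when the discount
and the payoff are measurable.

Our first result, Theorem \ref{main}, removes both the regularity
assumption and the continuity of $\sigma$ and $b$. What remains is the
well-posedness of the state equation, with uniqueness understood in the
pathwise sense. The main point is that pathwise uniqueness forces the
maximal and the minimal solution of the Isaacs equation to coincide.

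The analytic uniqueness theorems for this equation are of a different
nature. They allow measurable lower-order terms but need H\"older
leading coefficients with exponent near $1/2$ or larger; see
\cite{JS}, \cite{KrV}, \cite{Kr18}. They neither contain our result
nor follow from it. For one player and measurable coefficients, Criens,
Park, and Park \cite{CPP} identify the value of the relaxed problem
with an extremal solution.

One would like to have no uniqueness hypothesis at all. For measurable
coefficients the equation does not determine its solution, by the
examples of Nadirashvili \cite{Na} and Safonov \cite{Sa}. For
continuous coefficients, which is the setting of \cite{Kr13}, maximal
and minimal solutions exist \cite{CKLS}. As far as we know, it has
been open whether they always agree. Our second result, Theorem
\ref{counter}, shows that they may differ even for H\"older
coefficients. Moreover, Lipschitz games approximating the same H\"older
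coefficients may have different limiting values.

Several ideas are borrowed. We use the verification method of
\cite{Sw} and \cite{Kr13} and the cut-off equations of \cite{Kr12}.
Applying pathwise uniqueness to the limit of a pair of approximations
is the device of Gy\"ongy and Krylov \cite{GK}. Limits of processes
whose coefficients are changed on small sets also appear in
\cite{CPP}. In the counterexample, the idea of recovering an operator
from a function with indefinite differences of Hessians is that of
Nadirashvili and Vl\u{a}du\c{t} \cite{NV}; see \cite{Chu} for large
singular sets obtained for such equations. Oscillation on successive
scales is used for linear equations in \cite{Na}, \cite{Sa}, and
\cite{LST}.

The results are stated in Section \ref{s2}. Section \ref{s3} derives
smooth approximate solutions from pathwise uniqueness, and Section
\ref{s4} deduces Theorem \ref{main}. Sections \ref{s5} and \ref{s6}
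contain the counterexample.

\section{Main results}\label{s2}

Let $A$ and $B$ be separable metric spaces, $D\subset\bR^d$ a bounded
domain, $d_1\ge d$, and $g$ a bounded continuous function on $\bR^d$.
For $\alpha\in A$, $\beta\in B$ we are given a Borel function
$\Phi^{\alpha\beta}=(\sigma,b,c,f)^{\alpha\beta}$ on $\bR^d$, where
$\sigma$ is a $d\times d_1$ matrix, $b\in\bR^d$, $c\ge0$, and
$f\in\bR$. For symmetric matrices write $a:M={\rm tr}\,aM$ and
$|M|^2=M:M$. Let $\bS_\delta$ be the set of those with eigenvalues in
$[\delta,\delta^{-1}]$. Put $a=\sigma\sigma^*/2$ and
\begin{gather*}
L^{\alpha\beta}u=a^{\alpha\beta}:D^2u+b^{\alpha\beta}\cdot Du
-c^{\alpha\beta}u,\\
H[u]=H(u,Du,D^2u,x)=\sup_{\alpha\in A}\inf_{\beta\in B}
[L^{\alpha\beta}u+f^{\alpha\beta}].
\end{gather*}

\begin{assumption}\label{A1}
(i) For each $x$, $\Phi^{\alpha\beta}(x)$ is continuous in $\beta$,
and is continuous in $\alpha$ uniformly in $\beta$.

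(ii) We have $a^{\alpha\beta}\in\bS_\delta$ and
$|b^{\alpha\beta}|\le K_0$ for some constants $\delta>0$ and $K_0$.
The function
$\bar h=\sup_{\alpha,\beta}(c^{\alpha\beta}+|f^{\alpha\beta}|)$ is
finite and belongs to $L_d(D)$.

(iii) For each $\eps>0$ there is a compact set $\Gamma\subset D$ with
$|D\setminus\Gamma|<\eps$ such that the restrictions of the
$\Phi^{\alpha\beta}$ to $\Gamma$ are equicontinuous.
\end{assumption}

By (i), $A$ and $B$ can be replaced in $H$ by countable dense subsets
$A_0$ and $B_0$. Condition (iii) is a form of measurability. If $A$ and
$B$ are compact, it follows from (i) and Lusin's theorem for
$C(A\times B)$-valued functions. By Egorov's theorem it also follows
from the assumptions of \cite{Kr13} or \cite{Kr14}.

\begin{assumption}\label{A2}
On any stochastic basis carrying a Wiener process $w$, and for any
progressively measurable $\alpha_t$ and $\beta_t$, two solutions of
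\begin{equation}\label{sde0}
dx_t=\sigma^{\alpha_t\beta_t}(x_t)\,dw_t+b^{\alpha_t\beta_t}(x_t)\,dt
\end{equation}
starting at the same point are indistinguishable.
\end{assumption}

The game is that of \cite{Kr13}. Fix a complete stochastic basis with a
$d_1$-dimensional Wiener process $w$. Let $\frA$ and $\frB$ be the sets
of progressively measurable $A$- and $B$-valued processes. Say that two
processes agree up to $T$ if almost surely they are equal for almost
all $t\le T$. A progressively measurable process depending on controls
is {\em control adapted\/} if, for each $T$, its values agree up to $T$
whenever the controls do. The set $\bB$ of strategies consists of all
control adapted maps $\bbeta:\frA\to\frB$.

We keep the auxiliary parameter of \cite{Kr13}. Let
$p^{\alpha_\cdot\beta_\cdot}_t$ be a control adapted process in a
separable metric space. Let $\sigma^{\alpha\beta}(p,x)$ and
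$r^{\alpha\beta}(p,x)\in[\delta_1,\delta_1^{-1}]$, $\delta_1>0$, be
Borel functions of all their arguments such that
\begin{equation}\label{prop}
\tfrac12(\sigma\sigma^*)^{\alpha\beta}(p,x)
=r^{\alpha\beta}(p,x)a^{\alpha\beta}(x).
\end{equation}
With $r_t=r^{\alpha_t\beta_t}(p_t,x_t)$, the state equation is
\begin{equation}\label{sde}
dx_t=\sigma^{\alpha_t\beta_t}(p_t,x_t)\,dw_t
+r_tb^{\alpha_t\beta_t}(x_t)\,dt,\qquad x_0=x.
\end{equation}
In the basic case there is no $p$, $r\equiv1$, and \eqref{sde} is
\eqref{sde0}.

\begin{assumption}\label{A3}
For each $x$, equation \eqref{sde} has a control adapted solution
$x_t=x_t^{\alpha_\cdot\beta_\cdot x}$. We fix one.
\end{assumption}

\begin{assumption}\label{A4}
There is a nonnegative $G\in C(\bar D)\cap C^2(D)$, vanishing on
$\partial D$, with $L^{\alpha\beta}G\le-1$ in $D$ for all
$\alpha,\beta$.
\end{assumption}

Let $\tau$ be the first exit time of $x_t$ from $D$, and set
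$$
\phi_t=\int_0^tr_sc^{\alpha_s\beta_s}(x_s)\,ds,\qquad
f_t=r_tf^{\alpha_t\beta_t}(x_t),
$$
$$
v(x)=\inf_{\bbeta\in\bB}\sup_{\alpha_\cdot\in\frA}
E_x^{\alpha_\cdot\bbeta(\alpha_\cdot)}
\Big[g(x_\tau)e^{-\phi_\tau}+\int_0^\tau f_te^{-\phi_t}\,dt\Big].
$$
The indices of $E$ apply to everything inside the expectation.

Following \cite{CCKS}, we call $u\in C(D)$ an {\em $L_d$-viscosity
subsolution\/} if the essential upper limit at $x_0$ of
$H(u,D\varphi,D^2\varphi,x)$ is nonnegative whenever
$\varphi\in W^2_{d,loc}$ and $u-\varphi$ has a local maximum at $x_0$.
Supersolutions are defined symmetrically, and a solution is both.

\begin{theorem}\label{main}
Let Assumptions \ref{A1}--\ref{A4} hold.

(i) The function $v$ is bounded and continuous on $\bR^d$. It does not
depend on $p$ or on the stochastic basis.

(ii) For each $\alpha_\cdot,\beta_\cdot,x$ let $\gamma\le\tau$ be a
stopping time and let $\lambda_t\ge0$ be a progressively measurable,
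locally integrable process. Put $\psi_t=\int_0^t\lambda_s\,ds$. Then
\begin{multline}\label{dpp}
v(x)=\inf_{\bbeta\in\bB}\sup_{\alpha_\cdot\in\frA}
E_x^{\alpha_\cdot\bbeta(\alpha_\cdot)}
\Big[v(x_\gamma)e^{-\phi_\gamma-\psi_\gamma}\\
+\int_0^\gamma\{f_t+\lambda_tv(x_t)\}e^{-\phi_t-\psi_t}\,dt\Big].
\end{multline}

(iii) The function $v$ is the only $L_d$-viscosity solution of
$H[u]=0$ in $D$ which belongs to $C(\bar D)$ and equals $g$ on
$\partial D$. Every subsolution in $C(\bar D)$ which is $\le g$ on
$\partial D$ is $\le v$, and symmetrically for supersolutions.
\end{theorem}

\begin{remark}
Assumption \ref{A2} holds, by Gronwall's lemma, if
$$
2(x-y)\cdot(b^{\alpha\beta}(x)-b^{\alpha\beta}(y))
+\|\sigma^{\alpha\beta}(x)-\sigma^{\alpha\beta}(y)\|^2\le K_1|x-y|^2 .
$$
This allows discontinuous drifts. An Osgood modulus can be used on the
right as well. For $d=d_1=1$ and $b=0$, the local time argument of Le
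Gall \cite{LG} covers positive $\sigma$ with
$|\sigma^{\alpha\beta}(x)-\sigma^{\alpha\beta}(y)|^2\le|F(x)-F(y)|$,
where $F$ is bounded and increasing. Thus $\sigma$ may jump too.
\end{remark}

\begin{remark}
Two hypotheses are stronger than their counterparts in \cite{Kr13}.
First, Assumption \ref{A2} asks for uniqueness on every basis, not only
on the given one. Second, our form of \eqref{prop}, \eqref{sde},
$\phi_t$, and $f_t$ makes all smooth functions $p$-insensitive in the
sense of \cite{Kr13}. There this is required only of approximations to
$g$ and to the regular solutions. Without such solutions some condition
of this kind is needed, since otherwise $p_t=t$ would give a
time-inhomogeneous game.
\end{remark}

The following result takes the place of the regularity assumption of
\cite{Kr13}.

\begin{theorem}\label{approx}
Let Assumptions \ref{A1} and \ref{A2} hold, and let $\Omega\subset D$
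be a smooth domain. There is $u\in C(\bar\Omega)$, equal to $g$ on
$\partial\Omega$, such that for every $\eps>0$ one can find
$\hat u,\check u\in C^2(\bar\Omega)$ with
$$
\sup_\Omega(|\hat u-u|+|\check u-u|)
+\|(H[\hat u])^+\|_{L_d(\Omega)}+\|(H[\check u])^-\|_{L_d(\Omega)}
\le\eps .
$$
\end{theorem}

The last theorem shows that Assumption \ref{A2} cannot be replaced by
H\"older continuity in Theorem \ref{main} (iii).

\begin{theorem}\label{counter}
Let $d=d_1=2806$ and $b=c=f=0$. There exist a ball $D$, a smooth $g$,
compact $A$ and $B$, numbers $\delta,\theta\in(0,1)$ and $N$, and a
jointly continuous $\bS_\delta$-valued $a^{\alpha\beta}(x)$ with
$$
|a^{\alpha\beta}(x)-a^{\alpha\beta}(y)|\le N|x-y|^\theta,
$$
which have the following properties.

(i) There are two sequences of jointly continuous $\bS_\delta$-valued
coefficients $a^\pm_n$, each Lipschitz in $x$ uniformly in
$(\alpha,\beta)$, which converge uniformly to $a$. The values of the
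games with $\sigma=(2a_n^\pm)^{1/2}$ converge uniformly on $\bar D$ to
two different limits.

(ii) Both limits are viscosity solutions of $H[u]=0$ in $D$ equal to
$g$ on $\partial D$.
\end{theorem}

\begin{remark}
We make no attempt to optimize $d$ or $\theta$. The example necessarily
violates Assumption \ref{A2}. It does not decide whether \eqref{dpp}
survives when uniqueness is known only on the one given basis, and we
leave that question open.
\end{remark}

\section{Proof of Theorem \ref{approx}}\label{s3}

We use the following facts from \cite[Sections 2.2, 2.3, 2.10]{Kr77}.
Let $x_t$ be a uniformly nondegenerate It\^o process with bounded
coefficients, and let $\tau$ be its exit time from $\Omega\subset D$.
Then
\begin{equation}\label{kry}
\begin{gathered}
E\int_0^\tau|h(x_t)|\,dt\le N\|h\|_{L_d(\Omega)},\qquad E\tau^2\le N,\\
E\int_0^T|h(x_t)|\,dt\le N_T\|h\|_{L_d(\bR^d)}.
\end{gathered}
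\end{equation}
The constants depend only on $d$, the bounds on the coefficients, the
nondegeneracy constant, and the diameter of $D$ or $T$. For smooth
$\Omega$, It\^o's formula holds up to $\tau$ for functions in
$W^2_d(\Omega)$.

Until the last paragraph of this section, suppose that $c$ and $f$ are
bounded and $g$ is smooth. By \cite[Theorem 1.1]{Kr12} and its mirror
version there, there is a Lipschitz, uniformly elliptic operator
$\cP[u]=\cP(u,Du,D^2u)$, nonincreasing in $u$, with $\cP[0]=0$ and the
following property. For every $K\ge0$ the equations
\begin{equation}\label{cut}
\max(H[u_K],\cP[u_K]-K)=0,\qquad \min(H[v_K],K-\cP[-v_K])=0
\end{equation}
have solutions in $C^{1,1}_{loc}(\Omega)\cap W^2_q(\Omega)$, for all
$q<\infty$, equal to $g$ on $\partial\Omega$. Their H\"older norms in
$\bar\Omega$, with some fixed exponent, are bounded independently of
$K$.

The increments of the left-hand sides in \eqref{cut} are given by
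linear operators $L=a:D^2+b\cdot D-c$ with Borel coefficients and
$c\ge0$. Their bounds and ellipticity constants do not depend on $K$.
We call such operators {\em admissible}. Comparing with the zero
function, we see that each of $u_K,v_K$ satisfies an equation
\begin{equation}\label{lin}
Lu+f=0,\qquad L\text{ admissible},\quad |f|\le\sup\bar h .
\end{equation}
For $K<K'$ we have $L(u_K-u_{K'})\le0$ with an admissible $L$. Hence
$u_K$ decreases uniformly to a function $u^+$. Similarly $v_K$
increases uniformly to a function $u^-$. Since
$H[v_K]\ge0\ge H[u_K]$, we have $u^-\le u^+$.

\begin{lemma}\label{jets}
The jets $(u_K,Du_K,D^2u_K)$ and $(v_K,Dv_K,D^2v_K)$ converge in
measure on $\Omega$ to Borel functions $J^+$ and $J^-$. Moreover,
$H(J^\pm(x),x)=0$ almost everywhere.
\end{lemma}

Proof. Let $w=u_K-u_{K'}$, $K<K'$, so that $Lw\le0$. For $z\in\bR^2$,
$|z|<1$, set $W(x,z)=w(x)e^{z_1}\cos z_2$. Then
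$$
a:D_x^2W+b\cdot D_xD_{z_1}W-cD^2_{z_1}W+\Lambda\Delta_zW
=e^{z_1}\cos z_2\,Lw\le0 .
$$
For a large constant $\Lambda$ this is a uniformly elliptic inequality
without lower-order terms. We apply Lin's estimate for supersolutions
\cite[Proposition 3.1]{ASS}. It says that, in any compact subset, the
set where $D^2W$ has an eigenvalue below $-t\sup|W|$ has measure at
most $Nt^{-\nu}$ for large $t$, where $\nu>0$. The inequality itself
bounds the positive eigenvalues by the negative ones. Since
$\sup|w|\to0$ as $K\to\infty$, we get $D^2W\to0$ in measure. Therefore
$Dw\to0$ and $D^2w\to0$ in measure, and the jets of $u_K$ converge.

In particular, $\cP[u_K]$ converges in measure, so that
$|\{\cP[u_K]=K\}|\to0$. Outside this set $H[u_K]=0$. The argument for
$v_K$ is symmetric. This proves the lemma.

\medskip
Let $\cC$ be the class of bounded Borel functions $h$ on
$\bR^d\times\bR^d$ with the following property: for each $\eps>0$ there
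is a closed $\Gamma\subset\bR^d$ with $|\bR^d\setminus\Gamma|<\eps$
such that $h$ is continuous on $\Gamma\times\Gamma$. Consider the
equation
\begin{equation}\label{pair}
dZ_t=\Sigma(Z_t)\,dw_t+\mathsf b(Z_t)\,dt,\qquad Z=(X,Y),\quad
Z_0=(x_0,x_0).
\end{equation}
We assume that the entries of $\Sigma$ and $\mathsf b$ are in $\cC$,
and that each of the two $d\times d_1$ halves of $\Sigma$ is uniformly
nondegenerate. The whole matrix may degenerate.

\begin{lemma}\label{weak}
(i) Let $Z^n=(X^n,Y^n)$ be It\^o processes starting at $Z_0$ with
uniformly bounded coefficients $\sigma^n_t,b^n_t$. Let $X^n$ and $Y^n$
each be nondegenerate uniformly in $n$. Suppose that for all $T$
$$
E\int_0^T(\|\sigma^n_t-\Sigma(Z^n_t)\|+|b^n_t-\mathsf b(Z^n_t)|)\,dt
\to0 .
$$
Then a subsequence converges in law to a weak solution $Z$ of
\eqref{pair}. Along it
$E\int_0^Th(Z^n_t)\,dt\to E\int_0^Th(Z_t)\,dt$ for every $h\in\cC$.

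(ii) Equation \eqref{pair} has a weak solution.
\end{lemma}

Proof. (i) The laws are tight. The last estimate in \eqref{kry} passes
to both components of a limit $Z$, first for continuous and then for
Borel functions. A function $h\in\cC$ coincides on $\Gamma\times\Gamma$
with a continuous function having the same bound. Replacing $h$ by that
function changes $\int_0^Th(Z^n_t)\,dt$ and $\int_0^Th(Z_t)\,dt$ by at
most $N\eps^{1/d}$ in $L_1$. Hence we can pass to the limit in the
expectation of such an integral multiplied by any bounded continuous
functional of the path. This gives the last assertion and shows that
$Z$ solves the martingale problem for \eqref{pair}. So $Z$ solves
\eqref{pair} on an extension of the probability space.

(ii) Take a compact $\Gamma_n$ which fills the ball $\{|x|\le n\}$ up
to measure $1/n$ and is such that the coefficients are continuous on
$\Gamma_n\times\Gamma_n$. Let $\pi_n$ be a Borel nearest-point map onto
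$\Gamma_n$. Run the Euler scheme with the coefficients evaluated at
$(\pi_nX_s,\pi_nY_s)$, where $s$ is the last grid time before $t$. If
$X_t\in\Gamma_n$, then $|\pi_nX_s-X_t|\le2|X_s-X_t|$, and the same
holds for $Y$. By \eqref{kry} and uniform continuity, (i) applies if
the mesh tends to zero fast enough. This proves the lemma.

\begin{lemma}\label{equal}
We have $u^+=u^-$.
\end{lemma}

Proof. Fix $x_0\in\Omega$ and $\eps>0$. We let $L^{\alpha\beta}$ act on
jets in the obvious way. By Lemma \ref{jets} there are Borel functions
$\alpha(x)\in A_0$ and $\beta(\alpha,y)\in B_0$, $\alpha\in A_0$, such
that almost everywhere in $\Omega$
$$
\inf_{\beta}[L^{\alpha(x)\beta}J^++f^{\alpha(x)\beta}](x)\ge-\eps,
\qquad
[L^{\alpha\beta(\alpha,y)}J^-+f^{\alpha\beta(\alpha,y)}](y)\le\eps .
$$
Take them constant outside $\Omega$. The coefficients are bounded and
the jets converge in measure. So there are Borel sets
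$\Gamma_K\subset\Omega$ with $|\Omega\setminus\Gamma_K|\to0$ on which
the same inequalities hold for $u_K$ and $v_K$, with $2\eps$ in place
of $\eps$ and for all $\alpha\in A_0$. Notice that the selectors do not
depend on $K$.

For $(\alpha,\beta)=(\alpha(x),\beta(\alpha(x),y))$ put
$$
\Phi'(x,y)=\Phi^{\alpha\beta}(x),\qquad
\Phi''(x,y)=\Phi^{\alpha\beta}(y).
$$
Define $\Phi'_K$ by replacing $\Phi'$, for
$x\in\Omega\setminus\Gamma_K$, with the coefficients at $x$ of the
equation \eqref{lin} for $u_K$. There we take $\sigma=((2a)^{1/2},0)$.
Define $\Phi''_K$ in the same way, using $y$ and $v_K$. With the
evident notation,
\begin{equation}\label{ineq}
L'_Ku_K(x)+f'_K\ge-2\eps,\qquad L''_Kv_K(y)+f''_K\le2\eps .
\end{equation}
The first inequality holds for almost all $x\in\Omega$ and all $y$, and
the second for almost all $y\in\Omega$ and all $x$.

All these coefficients belong to $\cC$. To see this, give $A_0$ and
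$B_0$ the discrete topology and apply Lusin's theorem to the countably
many functions of one variable from which the coefficients are built.

Let $Z^K=(X^K,Y^K)$ be a weak solution of \eqref{pair} with the
diffusion and drift taken from $(\Phi'_K,\Phi''_K)$. By \eqref{kry} and
Lemma \ref{weak}, along a subsequence $Z^K$ converges in law to a
solution $(X,Y)$ corresponding to $(\Phi',\Phi'')$. Both $X$ and $Y$
solve \eqref{sde0} with the same Wiener process and the same controls
$$
\alpha_t=\alpha(X_t),\qquad \beta_t=\beta(\alpha_t,Y_t).
$$
By Assumption \ref{A2}, $X=Y$. Since $\Phi'=\Phi''$ on the diagonal,
we obtain for each $T$
\begin{equation}\label{close}
\sup_{t\le T}|X^K_t-Y^K_t|\to0\ \text{ in probability},\qquad
E\int_0^T|\Phi'_K-\Phi''_K|(Z^K_t)\,dt\to0 .
\end{equation}

Let $\varsigma$ be the minimum of $T$ and the exit times of $X^K$ and
$Y^K$ from $\Omega$. Let $\phi',\phi''$ be the time integrals of
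$c'_K,c''_K$ along $Z^K$. It\^o's formula and \eqref{ineq} give
\begin{multline*}
u_K(x_0)-v_K(x_0)\le E\Big[u_K(X^K_\varsigma)e^{-\phi'_\varsigma}
-v_K(Y^K_\varsigma)e^{-\phi''_\varsigma}\\
+\int_0^\varsigma(f'_Ke^{-\phi'_t}-f''_Ke^{-\phi''_t})\,dt
+4\eps\varsigma\Big].
\end{multline*}
If $\varsigma<T$, one of the two processes is on $\partial\Omega$,
where $u_K=v_K$. The functions $u_K,v_K$ are uniformly bounded and
equicontinuous. Also $E\varsigma\le N$, so that
$P(\varsigma=T)\le N/T$. Using \eqref{close}, we get
$u^+(x_0)-u^-(x_0)\le N(\eps+1/T)$, with $N$ independent of $\eps$ and
$T$. This proves the lemma.

\medskip
Now let $c,f,g$ be general. Truncate $c$ and $f$ at level $n$ and take
smooth $g_n\to g$ uniformly on $\bar\Omega$. Let $u^n$ be the common
limit given by Lemma \ref{equal} for these data. Let
$\hat u_n,\check u_n$ be the corresponding $u_K,v_K$, with $K$ so large
that they are within $1/n$ of $u^n$. Alexandrov's estimate says that
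for $u,u'\in W^2_d(\Omega)$
$$
u-u'\le\max_{\partial\Omega}(u-u')^++N\|(H[u]-H[u'])^-\|_{L_d(\Omega)},
$$
with $N$ independent of $c$ and $f$. Applied to the truncated operators
and the zero function, it bounds $\check u_n$ above and $\hat u_n$
below. Hence $\hat u_n,\check u_n$ are uniformly bounded, and
$$
\|(H[\hat u_n])^+\|_{L_d(\Omega)}+\|(H[\check u_n])^-\|_{L_d(\Omega)}
\le N\|\bar hI_{\bar h>n}\|_{L_d(\Omega)}\to0 .
$$
Applied to $\check u_n-\hat u_m$, the same estimate shows that $u^n$
converges uniformly. Finally, approximate $\hat u_n,\check u_n$ in
$W^2_d(\Omega)\cap C(\bar\Omega)$ by smooth functions. Theorem
\ref{approx} follows.

\section{Proof of Theorem \ref{main}}\label{s4}

In the next two lemmas $\Omega$ is a smooth domain with
$\bar\Omega\subset D$. The constants $N$ in their statements depend
only on $d,\delta,\delta_1,K_0$, and the diameter of $D$.

\begin{lemma}\label{ver}
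Let $u\in C^2(\bar\Omega)$, $x\in\Omega$, $\eps>0$, and
$h^{\alpha\beta}=L^{\alpha\beta}u+f^{\alpha\beta}$. Let $\tau_\Omega$
be the exit time of $x_t$ from $\Omega$, and put
$$
I^\pm(\alpha_\cdot,\beta_\cdot)=E_x^{\alpha_\cdot\beta_\cdot}
\int_0^{\tau_\Omega}(h^{\alpha_t\beta_t}(x_t))^\pm\,dt .
$$
(i) There is $\bbeta\in\bB$ such that for all $\alpha_\cdot\in\frA$
$$
I^+(\alpha_\cdot,\bbeta(\alpha_\cdot))
\le N\|(H[u])^+\|_{L_d(\Omega)}+N\eps .
$$
(ii) For each $\bbeta\in\bB$ there is $\alpha_\cdot\in\frA$ such that
$$
I^-(\alpha_\cdot,\bbeta(\alpha_\cdot))
\le N\|(H[u])^-\|_{L_d(\Omega)}+N\eps .
$$
\end{lemma}

Proof. The function $h^*=\sup_{\alpha,\beta}|h^{\alpha\beta}|$ is in
$L_d(\Omega)$. By Assumption \ref{A1} there is a compact
$\Gamma\subset\Omega$ with $\|h^*\|_{L_d(\Omega\setminus\Gamma)}\le\eps$
on which the $h^{\alpha\beta}$ are uniformly bounded and
equicontinuous. Choose $\mu>0$ such that they, and hence $H[u]$, differ
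by at most $\eps$ at points of $\Gamma$ at distance at most $3\mu$.

Let $\pi$ be a Borel nearest-point map onto a finite $\mu$-net of
$\Gamma$. For $y$ in the net choose $\alpha(y)$ and a Borel function
$\beta(\alpha,y)$ of $\alpha\in A$ so that
$$
\inf_\beta h^{\alpha(y)\beta}(y)\ge H[u](y)-\eps,\qquad
h^{\alpha\beta(\alpha,y)}(y)\le H[u](y)+\eps .
$$
With $t_n=[nt]/n$, use
$$
\beta_t=\beta(\alpha_t,\pi(x_{t_n}))\quad\text{in (i)},\qquad
\alpha_t=\alpha(\pi(x_{t_n}))\quad\text{in (ii)}.
$$
As in \cite{Kr13}, these controls are constructed recursively. Given
the control on $[0,k/n)$, continue it by the rule used on the last
interval, compute $x_{k/n}$, and redefine the control from $k/n$ on.
Because $x_t$ and $\bbeta$ are control adapted, the redefinition does
not change the trajectory up to $k/n$. By the same induction, the map
$\alpha_\cdot\mapsto\beta_\cdot$ in (i) belongs to $\bB$.

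If $x_t\in\Gamma$ and $|x_t-x_{t_n}|\le\mu$, then
$|x_t-\pi(x_{t_n})|\le3\mu$. In that case
$h^{\alpha_t\beta_t}(x_t)\le H[u](x_t)+3\eps$ in (i), and
$h^{\alpha_t\beta_t}(x_t)\ge H[u](x_t)-3\eps$ in (ii). By \eqref{kry},
the remaining times contribute at most
$$
N\eps+\sup_\Gamma h^*\,
\Big(T\sup_tP(|x_t-x_{t_n}|>\mu)+T^{-1}E\tau^2\Big).
$$
We take $T$ and then $n$ large, uniformly in the controls. One more use
of \eqref{kry} proves the lemma.

\begin{lemma}\label{cmp}
Let $u\in C(\bar\Omega)$ be an $L_d$-viscosity subsolution in $\Omega$
and let $\hat u\in C^2(\bar\Omega)$. Then
$$
u-\hat u\le\max_{\partial\Omega}(u-\hat u)^+
+N\|(H[\hat u])^+\|_{L_d(\Omega)} .
$$
The symmetric statement holds for supersolutions.
\end{lemma}

Proof. Put $h=(H[\hat u])^++\eps$. By \cite[Lemma 3.1]{CCKS} there is
$z\in W^2_{d,loc}(\Omega)\cap C(\bar\Omega)$, vanishing on
$\partial\Omega$, such that $0\le z\le N\|h\|_{L_d(\Omega)}$ and
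$$
a:D^2z+b\cdot Dz\le-h\quad\text{(a.e.) for all }a\in\bS_\delta,\
|b|\le K_0 .
$$
Suppose that $u-\hat u-z$ has a positive interior maximum. Near that
point $u\ge\hat u$, and so
$H(u,D(\hat u+z),D^2(\hat u+z),x)\le-\eps$. This contradicts the
definition of a subsolution. Letting $\eps\downarrow0$ proves the
lemma.

\medskip
Take smooth domains $D_n\uparrow D$ with $\bar D_n\subset D_{n+1}$, and
let $\tau_n$ be the exit times from them. For $h\in C(\bar D)$ set
$$
\xi^h_t=h(x_t)e^{-\phi_t}+\int_0^tf_se^{-\phi_s}\,ds .
$$

\begin{lemma}\label{bdry}
As $n\to\infty$,
$$
\Delta_n(h):=\sup_{x\in D,\,\alpha_\cdot,\beta_\cdot}
E_x^{\alpha_\cdot\beta_\cdot}
\sup_{\tau_n\le t\le\tau}|\xi^h_t-\xi^h_{\tau_n}|\to0 .
$$
\end{lemma}

Proof. All limits below are uniform in $x$ and the controls. Applying
It\^o's formula to $G$ between $\tau_n$ and $\tau_m$ and letting
$m\to\infty$, we find
$$
\delta_1E\int_{\tau_n}^\tau e^{-\phi_t}\,dt
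\le\sup_{D\setminus D_n}G\to0 .
$$
By \eqref{kry}, $E\phi_\tau$ and $E\tau^2$ are bounded. Hence
$\tau-\tau_n\to0$ in probability and in $L_1$. Since the coefficients
of \eqref{sde} are bounded,
$E\sup_{\tau_n\le t\le\tau}|x_t-x_{\tau_n}|\to0$. Also, for any $R$,
$$
E\int_{\tau_n}^\tau\bar h(x_t)\,dt\le RE(\tau-\tau_n)
+N\|\bar hI_{\bar h>R}\|_{L_d(D)},
$$
so the left-hand side tends to zero. The uniform continuity of $h$ now
proves the lemma.

\medskip
{\bf Proof of Theorem \ref{main}}. For a process $\xi$ write
$$
\langle\xi\rangle=\xi_\gamma e^{-\psi_\gamma}
+\int_0^\gamma\xi_t\lambda_te^{-\psi_t}\,dt .
$$
This is the average of $\xi$ against a random probability measure on
$[0,\gamma]$. Integration by parts shows that the expression in
brackets in \eqref{dpp} equals $\langle\xi^v\rangle$. If
$u\in C^2(\bar D_n)$ and $x\in D_n$, It\^o's formula gives
$$
E\langle\xi^u_{\cdot\wedge\tau_n}\rangle=u(x)
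+E\int_0^{\gamma\wedge\tau_n}
r_t[L^{\alpha_t\beta_t}u+f^{\alpha_t\beta_t}](x_t)
e^{-\phi_t-\psi_t}\,dt .
$$

Let $u_n$ be the function from Theorem \ref{approx} for $\Omega=D_n$,
extended by $g$ to $\bR^d$. Apply the last formula to $\hat u$ with
Lemma \ref{ver} (i), and to $\check u$ with Lemma \ref{ver} (ii).
Letting $\eps\downarrow0$, we obtain
\begin{equation}\label{dppn}
u_n(x)=\inf_{\bbeta\in\bB}\sup_{\alpha_\cdot\in\frA}
E_x^{\alpha_\cdot\bbeta(\alpha_\cdot)}
\langle\xi^{u_n}_{\cdot\wedge\tau_n}\rangle .
\end{equation}
For $x\notin D_n$ this identity is trivial.

Taking $\gamma=\tau$ and $\lambda=0$ in \eqref{dppn} gives
$|u_n-v|\le\Delta_n(g)\to0$. The functions $u_n$ are bounded and
continuous, and their construction does not involve $p$ or the basis.
This proves (i). For general $\gamma$ and $\lambda$, the right-hand
sides of \eqref{dppn} and \eqref{dpp} differ by at most
$\Delta_n(v)+\sup|u_n-v|$. This proves (ii).

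To prove (iii), choose $\hat u_n,\check u_n$ on $D_n$ from Theorem
\ref{approx} with $\eps=1/n$. Suppose that $v$ is not a subsolution.
After adding a small quadratic to the test function, we have
$\varphi\in W^2_d$ on a ball such that $v-\varphi$ has a strict maximum
at the center and $H(v,D\varphi,D^2\varphi,x)\le0$ in the ball. Then,
for some $a_n\in\bS_\delta$ and $|b_n|\le K_0$,
$$
(a_n:D^2+b_n\cdot D)(\check u_n-\varphi)
\ge-(H[\check u_n])^--\bar h|\check u_n-v| .
$$
The right-hand side tends to zero in $L_d$. By Alexandrov's estimate,
$v-\varphi$ attains its maximum on the boundary of the ball, which is a
contradiction. In the same way $v$ is a supersolution. The comparison
statements, and hence uniqueness, follow from Lemma \ref{cmp} applied
on $D_n$ to $\hat u_n$ and $\check u_n$ as $n\to\infty$. The proof is
complete.

\section{An auxiliary function}\label{s5}

The notation of this section and the next is independent of the
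preceding proofs. We build a function $V$ whose Hessians at any two
regular points have a uniformly indefinite difference. It is a sum of
oscillations on finer and finer scales. At each step three out of seven
blocks of variables do not oscillate, and any two such triples have a
block in common.

We fix a small $\kappa>0$, then a large $T$ with $T^{-2}\le\kappa/4$,
and then a large integer $L$. The symbols $o(\cdot)$ and $O(\cdot)$
refer to $L\to\infty$ with $\kappa,T$ fixed. They are uniform in all
levels, cells, and points. The exception is $O(\kappa)$, which stands
for a quantity bounded by an absolute constant times $\kappa$. The
positive constants $c,C$ may also depend on $L$.

\medskip
{\bf Polynomials.} Divide the $2806$ coordinates into $2800$
{\em long\/} and six {\em short\/} ones. The long ones are labeled
$(i,\nu)\in\bZ_7\times\bZ_{400}$, and those with the same $i$ form the
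$i$th {\em block}. The short ones form two ordered triples $Y_0,Y_1$,
and $Y_j$ means $Y_{j\bmod2}$. When a triple is under discussion, we
call its elements $1,2,3$.

Add an index $0$, with $\xi_0:=1$. Give this index and the six short
ones distinct labels $(7,\nu)$. Then every $m\in\{0,\dots,d\}$ has its
own label $(i_m,\nu_m)$. Fix a bijection
$e:\bZ_{14}\times\{0,\dots,7\}\to\{1,\dots,112\}$, and for
$r\in\bZ_{14}$ set
$$
p_r(\xi)=\sum_{i\in\bZ_7}\sum_{m=0}^d
\xi_m\,\xi_{(i,\nu_m+113)}\,\xi_{(i,\nu_m+113+e(r,i_m))} .
$$
The last two indices in a monomial are at cyclic distance
$e(r,i_m)\le112$, and they determine $i$, $r$, and $m$. If the first
index lies in the same block, it is at distance at least $113$ from
both of them. This gives the following property.

\medskip
(P) The diagonal of $D^2p_r$ is zero. For each $i,r,m$ there is an
entry in the $i$th diagonal block at which $D^2p_r$ equals $\xi_m$ and
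$D^2p_{r'}$ vanishes for all $r'\ne r$.
\medskip

For $l\in\bZ$ put $P_l=p_l$ if $7\nmid l$, and
$$
P_{7j}=p_{7j}+L^9(\xi_1^2/2+\xi_2^3/6-\xi_3^2/2),\qquad (1,2,3)=Y_j .
$$
Superscripts $(2)$ and $(3)$ will denote the quadratic and cubic parts
of a polynomial.

\medskip
{\bf Scales.} At step $l\in\bZ$ call the blocks in
$l+\{1,2,4\}\subset\bZ_7$, and their coordinates, {\em slow}. Any two
steps have a slow block in common. A block is slow in exactly three of
any seven consecutive steps. It is never slow three times in a row, and
it is slow at least once in any four consecutive steps.

Let $n_{lm}=1$ if $m$ is slow at step $l$, $n_{lm}=L^7$ for the other
long $m$, and $n_{lm}=L^4$ for short $m$. Put
$q=(1-2\kappa)/(1+2\kappa)$ and define diagonal matrices
$R_l=\diag(R_{lm})$ by
$$
R_{0m}=L^6\ \text{ ($m$ long)},\qquad R_{0m}=1\ \text{ ($m$ short)},
\qquad R_{l+1,m}=qR_{lm}/n_{lm}.
$$
Then $R_{l+7}=\rho R_l$, where $\rho=q^7L^{-28}$. Define amplitudes by
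$$
\mu_s=L^{-9-7.1s}\quad(0\le s\le6),\qquad \mu_{l+7}=T\rho^2\mu_l .
$$
We have
\begin{equation}\label{amp}
\mu_{l+1}/\mu_l=O(L^{-7.1}),\qquad
\mu_lR_{lm}^{-2}=o(T^j)\quad\text{for }7j\le l\le7j+7 .
\end{equation}
It suffices to check the second relation for $j=0$ and $l=s\le6$. For
short $m$ the power of $L$ is $-9+0.9s$. For long $m$ it is
$-21-7.1s+14n$, where $n$ counts the steps among $0,\dots,s-1$ at which
$m$ is not slow. Since $n\le\min(s,4)$, and $n\le3$ for $s=4$, this
power is at most $-0.3$.

\medskip
{\bf Cells.} A cell of level $l$ is a set $\{|\xi^l|_\infty<1\}$, where
$\xi^l=R_l^{-1}(x-\text{center})$. For each $l\le0$ there is one cell,
centered at the origin.

Given a cell of level $l\ge0$, divide the interval
$|\xi^l_m|\le1-2\kappa$ into $n_{lm}$ equal {\em periods}. Products of
periods are called {\em boxes}. In the coordinates
$\zeta=R_{l+1}^{-1}(x-x_*)$, the box with center $x_*$ is
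$\{|\zeta|_\infty\le1+2\kappa\}$. In each box place one cell of level
$l+1$ by setting
\begin{equation}\label{shift}
\xi^{l+1}=\zeta+T^{-2}\xi^{l-13}(x_*).
\end{equation}
Here $\xi^{l-13}$ refers to the cell of level $l-13$ containing the
box. The new cell contains $\{|\zeta|_\infty<1-\kappa/4\}$ and lies in
$\{|\zeta|_\infty\le1+\kappa\}$. The construction acts on each
coordinate separately. Thus the cells of a given level inside a given
cell are all the products of intervals from certain $d$ families.

Let $\mathcal E$ be the compact set of points which lie in cells of all
levels. A point has {\em generation\/} $j$ if it lies in a cell of
level $7j$ and in no cell of level $7j+7$.

\medskip
{\bf The function $V$.} Put
$$
\tilde P_l=(1-T^{-2})P_l^{(2)}+(1-T^{-2}\rho^2)P_l^{(3)},
$$
and define $\tilde p_l$ from $p_l$ in the same way. Fix smooth cut-off
functions $\chi$ and $\eta$ with values in $[0,1]$. The first equals
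one for $|\zeta|_\infty\le1+\kappa$ and is supported in
$|\zeta|_\infty<1+2\kappa$. The second equals one for
$|\xi|_\infty\le1-2\kappa$ and is supported in
$|\xi|_\infty\le1-\kappa$.

Let $S$ be a cell of level $7j+6$. Let $\varphi=(\varphi_m)$,
$m\in Y_{j+1}$, be bounded functions with mean zero on
$[-1-2\kappa,1+2\kappa]$. Define
$$
w_S[\varphi]=\eta(\xi^{7j+6})\sum_{m\in Y_{j+1}}\psi_m(x_m).
$$
Here $\psi_m''=\varphi_m(\zeta_m)$ on each period of $S$,
$\psi_m''=0$ outside the periods, and $\psi_m=0$ to the left of them.
We understand $\varphi_m(\zeta_m)$ to be zero outside the periods.
Since the means vanish,
\begin{equation}\label{psi}
\psi_m'=O(L^{-28}\rho^j),\qquad\psi_m=O(L^{-52}\rho^{2j}).
\end{equation}
The sides of $S$ are at least of order $L^{-24}\rho^j$, so that
\begin{equation}\label{wS}
D^2w_S[\varphi]=\eta(\xi^{7j+6})\diag(\varphi_m(\zeta_m))+o(1).
\end{equation}
The diagonal matrix is zero outside $Y_{j+1}$.

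From now on $\varphi_1,\varphi_2,\varphi_3$ are smooth, have mean zero
and compact support in $(-1-2\kappa,1+2\kappa)$, and are bounded
independently of $L$. We require that $\varphi_1\le1$,
$|\varphi_2|\le2$, $\varphi_3=-\varphi_1$, and
$$
\varphi_1(t)=1-T^{-2},\qquad\varphi_2(t)=(1-T^{-2}\rho^2)t
\qquad\text{for }|t|\le1+\kappa .
$$

Start with $V_0=\sum_{k=-13}^0\mu_kP_k(\xi^k)$. To obtain $V_{l+1}$
from $V_l$, add $\mu_{l+1}(\chi\tilde p_{l+1})(\zeta)$ in every box of
every cell of level $l$. If $l=7j+6$, also add $T^{j+1}w_S[\varphi]$ in
every cell $S$ of level $l$. Then in each cell of level $l$
$$
V_{l+1}-V_l=\mu_l\Psi_l(\xi^l).
$$
The function $\Psi_l$ is smooth, is supported in
$|\xi|_\infty\le1-\kappa$, and depends only on $l$ modulo $14$.
Moreover,
\begin{equation}\label{slow}
\|D_{mm'}\Psi_l\|_{C^1}=o(1)\quad\text{if $m,m'$ are slow at step $l$}.
\end{equation}
Indeed, only one of the three derivatives can produce a large factor.
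The terms in the boxes therefore contribute $O(L^{-7.1}L^7)$. By
\eqref{psi}, the term $w_S$ contributes $O(L^{51.6-52})$.

The functions $V_l$ converge uniformly to a function $V$. If $x$ has
generation $j$, then
\begin{equation}\label{V3}
V=V_{7j+7}\quad\text{and}\quad|D^3V|\le CT^j\rho^{-j}
\quad\text{within distance $c\rho^j$ of $x$}.
\end{equation}

\begin{lemma}\label{normal}
In a cell of level $l\ge0$, the function $V_l$ differs from
$\sum_{k=l-13}^l\mu_kP_k(\xi^k)$ by an affine function.
\end{lemma}

Proof. In a cell of level $l+1$, the difference $V_{l+1}-V_l$ equals
$\mu_{l+1}\tilde P_{l+1}(\zeta)$ up to an affine function. Write
$P=P_{l+1}=P_{l-13}$ and $\xi_*=\xi^{l-13}(x_*)$. Then
$\xi^{l-13}=\xi_*+\rho^2\zeta$ and $\rho^4\mu_{l-13}=T^{-2}\mu_{l+1}$.
Since $D^2P$ is affine, the Hessian in $\zeta$ of
$\mu_{l-13}P(\xi^{l-13})+\mu_{l+1}\tilde P_{l+1}(\zeta)$ is
$\mu_{l+1}(D^2P)(\zeta+T^{-2}\xi_*)$. Induction and \eqref{shift} prove
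the lemma.

\medskip
In particular, in a cell of level $7j$ the matrix $M=T^{-j}D^2V_{7j}$
satisfies
\begin{equation}\label{Mdiag}
(M_{11},M_{22},M_{33})=(1,\xi^{7j}_2,-1)\ \text{ on }Y_j,\qquad
|M_{mm}|\le1/T\ \text{ for }m\notin Y_j .
\end{equation}
Its off-diagonal entries are $o(1)$. By \eqref{amp} and \eqref{wS}, at
points of generation $j$ we have, with $1\in Y_j$,
\begin{equation}\label{size}
D_{11}V\ge T^j/2,\qquad|D^2V|\le CT^j .
\end{equation}

\begin{lemma}\label{indef}
Let $L$ be large. If $x,y\notin\mathcal E$ lie in cells of level $14$
and $t_1,t_2\ge0$, then the matrix $M=t_1D^2V(x)-t_2D^2V(y)$ has an
eigenvalue $\ge c|M|$ and an eigenvalue $\le-c|M|$.
\end{lemma}

Proof. For $r=0,\dots,13$ and $z=(z_0,z')\in\bR^{1+d}$ put
\begin{align*}
\Lambda_rz&=R_r^{-1}\big(z_0D^2P_r^{(2)}+D^2P_r^{(3)}(z')\big)R_r^{-1},\\
F_r(z)&=z_0R_r^{-1}(D^2\Psi_r)(z'/z_0)R_r^{-1}.
\end{align*}
The map $\Lambda_r$ is linear. The map $F_r$ is defined on the cone
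$|z'|_\infty\le z_0$, with $F_r(0)=0$. It is positively homogeneous and
Lipschitz there. The indices of $\Lambda$, $F$, and $z$ are read modulo
$14$.

Let $l(x)$ be the highest level of a cell containing $x$. For
$l(x)-13\le k\le l(x)$ let $r\in\{0,\dots,13\}$ be the residue of $k$.
Let $h_k$ be the number with $\mu_kR_k^{-2}=h_kR_r^{-2}$, and put
$z_r(x)=h_k(1,\xi^k(x))$. By Lemma \ref{normal},
$$
D^2V(x)=\sum_r\Lambda_rz_r(x)+F_{l(x)}(z_{l(x)}(x)).
$$
For $l(x)-13\le k<l(x)$, the matrix $F_k(z_k(x))$ is the Hessian at $x$
of $V_{k+1}-V_k$, and $x$ lies in a cell of level $k+1$. Therefore
\begin{equation}\label{tame}
F_k(z_k(x))\in\operatorname{range}\Lambda_{k+1}
\quad\text{whenever }k\not\equiv l(x).
\end{equation}

Let $r$ and $s$ be the residues of $l(x)$ and $l(y)$. Write
$z_k=t_1z_k(x)$ and $\bar z_k=t_2z_k(y)$. Choose a block $i$ which is
slow at both steps $r$ and $s$. A superscript $(i)$ denotes the $i$th
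diagonal block of a matrix, and $R_{ki}$ is the value of $R_k$ on that
block. By (P), for any $X=\sum_k\Lambda_ku_k$ the block $X^{(i)}$ is
traceless and
\begin{equation}\label{inj}
|X^{(i)}|\ge R_{ki}^{-2}|u_k|\quad\text{for all }k .
\end{equation}
In particular $|X|\le C|X^{(i)}|$. For $k=r,s$ put
$Z_k=F_k(z_k)-F_k(\bar z_k)$. By \eqref{slow},
\begin{equation}\label{lip}
|Z_k^{(i)}|\le o(1)R_{ki}^{-2}|z_k-\bar z_k|,\qquad
|Z_k|\le C|z_k-\bar z_k| .
\end{equation}

We claim that $M=X+Z$, where $X$ is as above and
\begin{equation}\label{claim}
|Z^{(i)}|\le o(1)|X^{(i)}|,\qquad|Z|\le C|X^{(i)}| .
\end{equation}
This will suffice. The traceless matrix $X^{(i)}$ has eigenvalues of
both signs which are comparable to $|X^{(i)}|$, with a constant
depending only on $d$. For large $L$ the same is true of $M^{(i)}$,
while $|M|\le C|X^{(i)}|$.

Put $X_0=\sum_k\Lambda_k(z_k-\bar z_k)$, so that
$M=X_0+F_r(z_r)-F_s(\bar z_s)$. There are three cases.

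{\em Case $s=r$}. Take $X=X_0$ and $Z=Z_r$. Then \eqref{claim} follows
from \eqref{inj} and \eqref{lip}.

{\em Case $s\not\equiv r,r\pm1$}. Take $X=X_0+F_r(\bar z_r)-F_s(z_s)$
and $Z=Z_r+Z_s$. By \eqref{tame}, $X$ has the required form, with
$u_r=z_r-\bar z_r$ and $u_s=z_s-\bar z_s$. We conclude as before.

{\em Case $s\equiv r+1$} (the case $r\equiv s+1$ is symmetric). Take
$X=X_0+F_r(\bar z_r)$ and $Z=Z_r-F_s(\bar z_s)$. Again
$u_r=z_r-\bar z_r$, so only $F_s(\bar z_s)$ remains to be estimated.
Suppose that it is not zero, and let $k=l(y)$. Then
$|\xi^k(y)|_\infty\le1-\kappa$, so that $|\zeta|_\infty\le1-3\kappa/4$
in the box containing $y$. On the other hand, $x$ lies in no cell of
level $l(x)+1$, so it has $|\zeta|_\infty\ge1-\kappa/4$ with respect to
every box of its cell. The boxes are placed in the same way in all
cells of levels congruent to $r$. Hence
$$
|\xi^{l(x)}(x)-\xi^{k-1}(y)|\ge q\kappa L^{-7}/2 .
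$$
For $|\xi|_\infty\le1$ we have
$\bar h|\xi-\bar\xi|\le(1+\sqrt d)|h(1,\xi)-\bar h(1,\bar\xi)|$. With
$\bar h=t_2h_{k-1}$ this gives $\bar h=O(L^7)|u_r|$. Finally,
$R_{ki}=qR_{k-1,i}$, and so \eqref{slow} and \eqref{amp} yield
$$
|F_s^{(i)}(\bar z_s)|=o(1)t_2\mu_kR_{ki}^{-2}
=o(L^{-7})\bar hR_{ri}^{-2}=o(1)R_{ri}^{-2}|u_r| .
$$
Also $|F_s(\bar z_s)|\le C\bar h\le C|u_r|$. This gives \eqref{claim}
and proves the lemma.

\section{Proof of Theorem \ref{counter}}\label{s6}

We now build a function $U$ whose Hessian is, on small scales, close to
a multiple of that of $V$, and such that $U-V$ violates the maximum
principle. The multiplier is chosen by bisection. Put $\eps_j=(3/5)^j$,
and fix a large $j_0$ and a cell $Q_0$ of level $7j_0$. The constants
$c,C$ do not depend on $j_0$.

\begin{lemma}\label{U}
If $\kappa$ is small and $T$ and then $L$ are large, there are
$C^{1,1}$ functions $U_j$, $j\ge j_0$, which converge uniformly on
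$Q_0$ to a function $U$ and have the following properties.

(i) We have $U=U_j$ near every point outside the cells of level $7j$.
Almost everywhere in these cells $D_{11}U_j\ge T^j/4$, where
$1\in Y_j$.

(ii) At almost every point of generation $j$, and for every real $t$,
the matrix $D^2U-tD^2V$ has a positive eigenvalue which is at least
$c|D^2U-tD^2V|$. Moreover, $|D^2U-c'D^2V|\le C\eps_jT^j$ for some
$c'\in[1/2,2]$.

(iii) There is a ball $D$ with $\bar D\subset Q_0$, of radius
$\rho^{j_0}/20$, at whose center $U-V$ is greater than
$\max_{\partial D}(U-V)$.
\end{lemma}

Proof. Put $\lambda=20\kappa$, $\vartheta_1=\vartheta_3=-1$, and
$\vartheta_2(t)=(1/3-t^2)/10$. We shall assign a number $c_Q$ to every
cell $Q\subset Q_0$ of level $7j$. In $Q$ write $\xi=\xi^{7j}$ and
$$
M=T^{-j}D^2V_{7j},\qquad
W=\eps_j^{-1}T^{-j}D^2(U_j-c_QV_{7j}).
$$
The induction hypothesis is that almost everywhere in $Q$:

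(a) all entries of $W$ have absolute value at most $20$;

(b) $W_{mm}\ge\vartheta_m(\xi_m)-1/100$ for $m\in Y_j$;

(c) $W_{mm}\ge2|M_{mm}|+1/T$ for every $m$ with $|\xi_m|\ge1-\lambda$.

\medskip
{\em Start}. Put $c_{Q_0}=1$ and
$U_{j_0}=V_{7j_0}+\eps_{j_0}T^{j_0}w$, where $w=\sum_mw_m(x_m)$. We
take $w_m''=\vartheta_m(\xi_m)$ for $m\in Y_{j_0}$ and $w_m''=-1$
otherwise, and we add $10$ to $w_m''$ where $|\xi_m|\ge1-\lambda$. Then
(a)--(c) hold. Let $x_0$ be the point with all $\xi_m=3/4$, and
normalize $w$ by $Dw(x_0)=0$.

\medskip
{\em Inductive step}. Fix $Q$ of level $7j$ and a coordinate $m$. The
cells of level $7j+7$ in $Q$ are products of intervals. Let $G_m$ be
the complement of the union of the central parts
$|\xi^{7j+7}_m|<1-\lambda$ of the intervals in coordinate $m$.

Among the steps $7j,7j+1,7j+2$ take the first at which $n_{lm}>1$, and
call its periods in coordinate $m$ {\em basic}. They have length
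$O(L^{-1}\rho^j)$. Their union contains $\{|\xi_m|\le1-\lambda\}$ and
lies in $\{|\xi_m|\le1-2\kappa\}$. The relative measure of $G_m$ in
each of them is $O(\kappa)$.

On each basic period let $\gamma_m''$ be the indicator of $G_m$ minus
its $L_2$-projection onto the affine functions. We can choose
$\gamma_m$ so that it vanishes together with $\gamma_m'$ at both ends.
Extend it by zero outside the basic periods. Then
$$
\gamma_m''=I_{G_m}+O(\kappa)\ \text{ on the basic periods},\quad
\gamma_m'=O(L^{-1}\rho^j),\quad\gamma_m=O(L^{-2}\rho^{2j}).
$$
Put $k_m=10T$ for $m\in Y_{j+1}$ and $k_m=50$ otherwise.

Let $S\subset Q$ be a cell of level $7j+6$, and let $2\in Y_j$. If
$S\subset\{\xi_2\ge-\kappa\}$, put $c_S=c_Q+\eps_j/2$. Otherwise
$S\subset\{\xi_2\le\kappa\}$, because $S$ is small, and we put
$c_S=c_Q-\eps_j/2$. The cells of level $7j+7$ in $S$ receive the number
$c_S$. All these numbers differ from $1$ by at most $2\eps_{j_0}$.

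Let $\tilde\vartheta_1=\tilde\vartheta_3=-\varphi_1$. Let
$\tilde\vartheta_2$ be $\vartheta_2$ minus its mean over
$[-1-2\kappa,1+2\kappa]$; this mean is $O(\kappa)$. In $Q$ define
\begin{multline*}
U_{j+1}=U_j+c_Q(V_{7j+6}-V_{7j})
+\eps_jT^j\eta(\xi)\sum_mk_m\gamma_m(x_m)\\
+\sum_SI_S\big\{c_S(V_{7j+7}-V_{7j+6})
+\eps_{j+1}T^{j+1}w_S[\tilde\vartheta]\big\}.
\end{multline*}
The added terms have compact support in $Q$ and are
$o(T^j\rho^{2j})$. Outside the cells of level $7j$ we put
$U_{j+1}=U_j$.

For real $t$ put $\tau=(t-c_Q)/\eps_j$. In $S$ also put
$\tau'=(t-c_S)/\eps_{j+1}$ and $\eta_S=\eta(\xi^{7j+6})$. Outside all
the $S$ let $\eta_S=0$. By \eqref{amp} and \eqref{wS}, the matrix
$Z=\eps_j^{-1}T^{-j}D^2(U_{j+1}-tV_{7j+7})$ satisfies
\begin{multline}\label{Z}
Z=W-\tau M+\eta(\xi)\diag(k_m\gamma_m'')\\
+\tfrac35T\eta_S\diag_{m\in Y_{j+1}}
\big((\tilde\vartheta_m-\tau'\varphi_m)(\zeta_m)\big)+o(1)(1+|\tau|).
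\end{multline}

Consider a cell of level $7j+7$ in $S$. There $\eta(\xi)=\eta_S=1$, and
the new matrix $W$ is $Z/(\frac35T)$ taken at $t=c_S$, that is, at
$|\tau|=1/2$ and $\tau'=0$. Its entries are at most
$50/3+1+O(\kappa)+200/T$ in absolute value, which gives (a). For
$m\in Y_{j+1}$ its diagonal entry is at least
$$
\tilde\vartheta_m(\zeta_m)-O(\kappa)-40/T
\ge\vartheta_m(\xi^{7j+7}_m)-O(\kappa)-40/T,
$$
which gives (b). If $|\xi_m^{7j+7}|\ge1-\lambda$, then
$\gamma_m''\ge0.9$. The new $W_{mm}$ is then at least $10$ for
$m\in Y_{j+1}$ and at least $30/T$ for the other $m$. With
\eqref{Mdiag} this gives (c). The induction is complete, and (i)
follows from (a) and \eqref{Mdiag}.

\medskip
{\em Proof of (ii)}. Let $x\in Q$ have generation $j$. Near $x$ we have
$U=U_{j+1}$ and $V=V_{7j+7}$. By \eqref{Z}, $|Z|\le C(1+|\tau|)$. For
$\tau=0$ this is the last assertion of (ii). It remains to find, for
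each $\tau$, a diagonal entry of $Z$ which is at least $c(1+|\tau|)$.
For $m\in Y_j$, (b) gives
$$
Z_{mm}\ge\vartheta_m(\xi_m)-1/100-\tau M_{mm}-O(\kappa)-o(1)(1+|\tau|).
$$
If $\tau\le-1.1$, then $Z_{11}\ge(1+|\tau|)/30$. If $\tau\ge1.1$, the
same holds for $Z_{33}$. So let $|\tau|<1.1$.

Suppose that $x\in S$ and $|\tau'|\ge1$. If $c_S>c_Q$, this means that
$\tau\le-0.1$, while $\xi_2\ge-\kappa$. Then
$\vartheta_2(\xi_2)-\tau\xi_2\ge1/30-O(\kappa)$, and hence
$Z_{22}\ge1/50$. The case $c_S<c_Q$ is symmetric.

In the remaining situation $\eta_S=0$ or $|\tau'|<1$. Then the entries
of the term containing $\eta_S$ in \eqref{Z} are at least $-2T$. Here
we use $\varphi_1\le1$ and the identities
$$
\tilde\vartheta_1-\tau'\varphi_1=-(1+\tau')\varphi_1,\qquad
\tilde\vartheta_3-\tau'\varphi_3=-(1-\tau')\varphi_1 .
$$
Suppose first that some $x_m$ is outside the basic periods. Then
$|\xi_m|\ge1-\lambda$, $\gamma_m''=0$, and $x$ lies in no $S$. So (c)
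gives $Z_{mm}\ge1/T-o(1)$. Suppose next that all coordinates of $x$ are
in basic periods, so that $\eta(\xi)=1$. Since $x$ is in no cell of
level $7j+7$, some $x_m$ belongs to $G_m$. For this $m$ we get
$Z_{mm}\ge-22+45-o(1)$ if $m\notin Y_{j+1}$, and
$Z_{mm}\ge-22+9T-2T-o(1)$ if $m\in Y_{j+1}$. This proves (ii).

\medskip
{\em Proof of (iii)}. In the ball $D$ of radius $\rho^{j_0}/20$ about
$x_0$ we have $0.7<\xi_m<0.8$ for all $m$. Thus $w_m''\le-1/100$ there,
and $w(x_0)-\max_{\partial D}w\ge10^{-5}\rho^{2j_0}$. The numbers $c_Q$
and $c_S$ are within $2\eps_{j_0}$ of $1$, so summing the increments
gives
$$
U-V=\eps_{j_0}T^{j_0}\big(w+o(\rho^{2j_0})\big)
$$
uniformly in $j_0$. This proves (iii) and the lemma.

\medskip
Now $L$ is fixed. Define $\theta\in(0,1/2)$ by $\rho^{2\theta}=3/5$.
Let $D'$ be the set of points of $D\setminus\mathcal E$ at which Lemma
\ref{U} (ii) holds.

\begin{lemma}\label{sep}
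There are $\delta_0>0$ and $C_1$, independent of large $j_0$, such that
for all $x\in D'$ and $y\in D\setminus\mathcal E$ some
$a\in\bS_{\delta_0}$ satisfies
$$
a:D^2U(x)\ge0,\qquad a:D^2V(y)\le C_1|x-y|^\theta|D^2V(y)| .
$$
\end{lemma}

Proof. Let $M_1,M_2$ be symmetric matrices such that every
$M=t_1M_1-t_2M_2$, $t_1,t_2\ge0$, has an eigenvalue $\ge c|M|$. For
small $\delta=\delta(c,d)$ we then have
$\max_{a\in\bS_\delta}a:M\ge0$ for each such $M$. By the minimax
theorem there is one $a\in\bS_\delta$ with $a:M_1\ge0\ge a:M_2$. Lemmas
\ref{indef} and \ref{U} show that this applies to both pairs
$$
(D^2U(x),D^2V(x))\qquad\text{and}\qquad(D^2V(x),D^2V(y)).
$$

Let $x$ have generation $j\ge j_0$. If $|x-y|\le\rho^{2j}$, take the
matrix $a$ for the first pair. By \eqref{V3},
$$
|D^2V(x)-D^2V(y)|\le CT^j\rho^{-j}|x-y|\le CT^j|x-y|^{1/2}.
$$
For large $j_0$, \eqref{size} then gives $|D^2V(y)|\ge T^j/4$, and the
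assertion follows.

If $|x-y|>\rho^{2j}$, then $\eps_j\le|x-y|^\theta$. Take the matrix $a$
for the second pair and add $C'\eps_j$ to its entry $(1,1)$, where
$1\in Y_j$. Here $C'$ is a large constant, and $j_0$ is so large that
$C'\eps_{j_0}\le1$. By \eqref{size} and Lemma \ref{U} (ii), the new
matrix satisfies
$$
a:D^2U(x)\ge(C'/4-C)\eps_jT^j\ge0,\qquad
a:D^2V(y)\le C'\eps_j|D^2V(y)| .
$$
This proves the lemma.

\medskip
{\bf Proof of Theorem \ref{counter}}. Fix $j_0$ so large that
$C_1(\operatorname{diam}D)^\theta\le\delta_0/2$, and put
$\omega(s)=\min(C_1s^\theta,\delta_0/2)$. Let $A$ be the closure of the
set of pairs
$$
(x,\,D^2U(x)/|D^2U(x)|),\qquad x\in D'.
$$
Let $B$ be the set of pairs $(a,e)$, where $a\in\bS_{\delta_0}$ and $e$
is a symmetric matrix with $|e|\le1$. For $\alpha=(x,M)$ and
$\beta=(a,e)$ define
\begin{equation}\label{coef}
a^{\alpha\beta}(y)=a+(a:M)^-\frac{M^+}{|M^+|^2}+\omega(|y-x|)\,e,
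\end{equation}
where $M^+$ is the positive part of $M$. Lemma \ref{U} (ii) with $t=0$
gives $|M^+|\ge c$ on $A$. Thus $a^{\alpha\beta}(y)$ is jointly
continuous, takes values in some $\bS_\delta$, and is
$\theta$-H\"older in $y$ uniformly in $(\alpha,\beta)$.

The sum of the first two terms in \eqref{coef} has a nonnegative
product with $M$. Choosing the $\alpha$ which corresponds to $x$, we
get $H[U](x)\ge0$ for $x\in D'$. Next let $y\in D\setminus\mathcal E$,
and let $\alpha$ correspond to some $x\in D'$. Take $a$ from Lemma
\ref{sep} and $e=-D^2V(y)/|D^2V(y)|$. The second term in \eqref{coef}
vanishes, and $a^{\alpha\beta}(y):D^2V(y)\le0$. Such $\alpha$ are dense
in $A$, so that $H[V](y)\le0$.

We claim that $U$ is a viscosity subsolution in all of $D$. Let $\phi$
be of class $C^2$ and let $U-\phi$ have a strict local maximum at $x$.
Then $U_j-\phi$ has a local maximum at some $x_j\to x$. By Bony's
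maximum principle there are points $y_j\to x$, outside any prescribed
null set, at which $D^2U_j\le D^2\phi+I/j$. By Lemma \ref{U} (i), for
large $j$ the point $y_j$ cannot lie in a cell of level $7j$. Hence
$U_j=U$ near $y_j$, and we may assume that $y_j\in D'$. Letting
$j\to\infty$ gives $H[\phi](x)\ge0$. In the same way $V$ is a
supersolution, because $D_{33}V_{7j}=-T^j$ in the cells of level $7j$.
For continuous operators, the notions of viscosity and $L_d$-viscosity
sub- and supersolutions agree \cite[Proposition 2.9]{CCKS}.

By Lemma \ref{U} (iii), we can subtract a constant from $U$ and choose
a smooth bounded $g$ so that $U\le g\le V$ on $\partial D$ and
$U(x_0)>V(x_0)$. Define $a_n^\pm$ by \eqref{coef} with $\omega$
replaced by the Lipschitz functions
$$
\omega_n^-(s)=\min(\omega(s),ns)\le\omega(s)\le
\omega_n^+(s)=\omega(\max(s,1/n)).
$$
These converge uniformly to $\omega$. The infimum over $e$ contributes
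$-\omega|D^2u|$ to the operator, so the corresponding operators satisfy
$H_n^+\le H\le H_n^-$. Therefore $U$ is a subsolution for $H_n^-$ and
$V$ is a supersolution for $H_n^+$.

The games with $\sigma=(2a_n^\pm)^{1/2}$ satisfy Assumptions
\ref{A1}--\ref{A4}. By Theorem \ref{main} (iii), their values
$v_n^\pm$ solve $H_n^\pm[v_n^\pm]=0$ and satisfy
$$
v_n^-(x_0)\ge U(x_0)>V(x_0)\ge v_n^+(x_0).
$$
They are uniformly bounded and equicontinuous on $\bar D$ by the global
H\"older estimates \cite[Section 4.3]{CC}. After passing to
subsequences, they converge uniformly. By stability, the limits are
viscosity solutions of $H[u]=0$ with boundary data $g$. The two limits
differ at $x_0$, and the proof is complete.

\end{document}
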